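\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{thmtools, thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,style=plain]{thm}
\declaretheorem[name=Proposition,style=plain,numberwithin=section]{prop}
\declaretheorem[name=Lemma,style=plain,sibling=prop]{lem}
\declaretheorem[name=Definition,style=definition,sibling=prop]{defn}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
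\newcommand{\cwedge}{{~\wedge\!\!\!\!\!\bigcirc~}}

\title[Cauchy horizons emanating from infinity]{Generic vacuum spacetimes have no regular Cauchy horizons emanating from infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal development of generic asymptotically flat vacuum data cannot be extended across any point whose past contains an unbounded part of the initial hypersurface. No symmetry, smallness or closeness to a Kerr solution is assumed. The data are smooth, genericity is measured with a weighted \(H^s\)-norm at infinity, and the class of extensions depends on \(s\). In \(3+1\) dimensions with \(s=2\) it contains all \(C^2\)-extensions.
\end{abstract}

\maketitle

\section{Introduction}
The singularity theorems produce incomplete geodesics, but they do not say whether these end in a singularity \cite[Chapter 8]{HawkingEllis}. Inside a rotating Kerr black hole, observers leave the maximal globally hyperbolic development through a smooth Cauchy horizon. The \emph{strong cosmic censorship conjecture} asserts that this does not happen for generic vacuum data.

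Larsson \cite{Larsson} showed that the genericity hypothesis of the Hawking--Penrose theorem holds on a residual set of Lorentzian metrics, and pointed to genericity among Ricci flat metrics as the more interesting problem. Here we work among Ricci flat metrics and ask what is generically true of the conclusion of the singularity theorems.

The original evidence for the conjecture is Penrose's blue-shift argument \cite{Penrose}. An observer who approaches the Cauchy horizon receives signals from arbitrarily distant parts of the initial hypersurface in finite proper time, and these should pile up into a singularity. This has been confirmed for a spherically symmetric matter model by Luk and Oh \cite{LukOh}. For vacuum black holes which settle down to a rotating subextremal Kerr solution, Dafermos and Luk \cite{DafermosLuk} showed that the metric extends continuously. Luk and Sbierski \cite{LukSbierski} and Gurriaran \cite{Gurriaran} excluded Lipschitz extensions under assumptions on the late-time tails. The preprint \cite{OpenAI} obtains generic inextendibility with square-integrable connection near two-ended Kerr data. All these vacuum results are perturbations of a Kerr solution. For large data it is not known what the development looks like, or whether it settles down at all.

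We will prove Penrose's instability for data of arbitrary size, with no information about the development. Let \(\Sigma\) be a connected manifold of dimension \(n\geq3\) which is the union of a compact set and a finite, nonzero number of Euclidean ends. Fix a Riemannian metric \(e\) and a smooth function \(r\geq1\) which outside a compact set are the Euclidean metric and \(|x|\). With \(D\) denoting the connection of \(e\), the space \(H^s_\tau\) is defined by the norm
\[
\|u\|_{H^s_\tau}^2=\sum_{j=0}^s\int_\Sigma r^{2(\tau+j)-n}|D^ju|^2\dvol_e .
\]
Thus \(\tau\) is the rate of decay.

\begin{defn}
Let \(\cX=H^s_\tau\times H^{s-1}_{\tau+1}\). We denote by \(\cD=\cD^{s,\tau}(\Sigma)\) the set of smooth solutions \(d=(h,k)\) of the vacuum constraint equations
\[
\Phi(h,k):=\bigl(\mathrm{Scal}_h+(\tr_hk)^2-|k|_h^2,\ \Div_hk-d\tr_hk\bigr)=0
\]
with \(h\) Riemannian and \((h-e,k)\in\cX\). Its topology is generated by the norm of \(\cX\) together with all \(C^j\)-norms on compact sets. The maximal globally hyperbolic development of \(d\) is denoted by \(M(d)\).
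\end{defn}

\begin{defn}
An \emph{\(H^s\)-extension} of a spacetime \((M,g)\) is a connected smooth manifold \(\widetilde M\) which contains \(M\) as a proper open submanifold, together with a continuous Lorentzian metric \(\tilde g\) of class \(H^s_{\mathrm{loc}}\) which extends \(g\). If \(s\leq n/2+1\) we also require \(\tilde g\) to be locally Lipschitz. No field equation or causality condition is imposed on \(\tilde g\).
\end{defn}

\begin{defn}
A \emph{future exit curve} in an extension of \(M=M(d)\) is a smooth timelike curve \(\gamma\colon[t_-,0]\to\widetilde M\) such that \(\gamma|_{[t_-,0)}\) is a future directed curve in \(M\) and \(\gamma(0)\notin M\). Its \emph{trace} is the set \(I^-(\gamma([t_-,0)))\cap\Sigma\), where the past is taken in \(M\). Past exit curves and their traces are obtained by reversing time.
\end{defn}

The curves which cross the Cauchy horizon of Kerr have unbounded trace. This is the sense in which that horizon emanates from infinity.

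\begin{restatable}[Cauchy horizons emanating from infinity are unstable]{thm}{mainthm}\label{thm:main}
Let \(n\geq3\), let \(s>n/2\) be an integer, and suppose that
\[
0<\tau<n-2,\qquad \tau\leq\frac{n-1}2 .
\]
Then there is a dense residual set \(\mathcal G\subseteq\cD^{s,\tau}(\Sigma)\) such that for \(d\in\mathcal G\), every exit curve in every \(H^s\)-extension of \(M(d)\) has relatively compact trace.
\end{restatable}

For \(n=3\) the theorem covers all \(s\geq2\) and all \(\tau\in(0,1)\), which are all the decay rates that allow a nonzero mass term. The choice \(s=2\), \(\tau=1/2\) gives the smooth solutions in Bartnik's phase space \cite{BartnikPhase}. For generic such data no observer with unbounded trace can enter a \(C^2\)-extension, or even a \(C^{1,1}\)-extension. It does not matter how many black holes form, whether they become extremal, or whether weak cosmic censorship holds. For \(s>n/2+1\) the excluded regularity is exactly the one which the Einstein equations propagate, so the instability is not caused by a loss of derivatives.

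Every extension contains an exit curve \cite{SbierskiC0}. Hence strong cosmic censorship for \(H^s\)-extensions holds in \(\cD\) if and only if the data which admit an exit curve with relatively compact trace form a meagre set. The past of such a curve is determined by a compact piece of the data (compare \cite{Christodoulou}). We prove nothing about these curves, so the theorem is not the full conjecture. The topology also matters: only \(s\) derivatives are controlled at infinity, and the regularity of the extensions is tied to the same \(s\). Near Kerr, the result of \cite{OpenAI} is stronger in both respects.

The proof starts from a lower bound which needs nothing but causality. An exit curve with unbounded trace receives light rays from large radii \(R\) whose blue-shift is an arbitrarily large multiple of \(R\). Along such a ray we send a gravitational wave of very high frequency. If it has size one in \(\cX\), its \(s\)-th derivatives initially have \(L^2\)-norm \(R^{n/2-s-\tau}\). A blue-shift by a factor \(B\) multiplies this by \(B^{s-1/2}\), so the wave arrives with a large multiple of \(R^{(n-1)/2-\tau}\). The frequency is chosen after the ray, which is why no estimates for the background are needed. The remaining work is to turn the wave into an exact solution, and to show that an extension of the perturbed spacetime cannot hide it by a boost.

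Several ingredients have precedents. Earman and Norton \cite{EarmanNorton} discussed the divergent blue-shift at events whose past contains an infinitely long worldline. High-frequency beams were applied to Cauchy horizons for linear waves by Sbierski \cite{SbierskiBeams}. Measuring data and extensions with the same regularity was advocated, also for linear waves, by Dafermos and Shlapentokh-Rothman \cite{DSR}. Our ansatz for the wave goes back to Choquet-Bruhat \cite{CBWaves}, and our treatment of the constraints combines \cite{CorvinoSchoen} with \cite{MaoTao}. The use of parallel transport along causal curves to control boosts comes from \cite{SbierskiHolonomy}.

\subsection{Notation}
We fix \(n\), \(s\) and \(\tau\) as in the theorem, and note that \(s\geq2\). Given \(d\in\cD\), we write \((M,g)=M(d)\) and let \(\nu\) be the future unit normal of \(\Sigma\). For a future unit timelike vector \(T\), the norm defined by \(g+2T^\flat\otimes T^\flat\) is denoted by \(|\cdot|_T\). Such vectors at a point form a hyperbolic space, whose distance \(\theta\) is given by \(\cosh\theta(T,T')=-g(T,T')\). A tensor \(S\) of rank \(m\) satisfies
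\begin{equation}\label{eq:boost}
|S|_T\leq e^{m\theta(T,T')}|S|_{T'} .
\end{equation}
In \(\nabla^{s-2}\Rm(g')\), both the curvature and the connection are those of \(g'\). The symbol \(\cwedge\) is the Kulkarni--Nomizu product. The frequency \(\lambda\) is always assumed to be large. Constants implicit in \(\lesssim\) and \(O(\cdot)\) may depend on everything except \(\lambda\). Standard facts about \(\cD\) and \(M(d)\) are collected in Appendix~\ref{app}.

\section{Rays with large blue-shift}
In this section we find the rays along which waves will be sent. We only consider radii \(R\) so large that \(S_R=\{r=R\}\) is a union of coordinate spheres in the ends.

\begin{defn}
A \emph{radial ray of radius \(R\)} is a future directed null geodesic \(c\colon[0,\sigma_*]\to M\) such that \(c(0)\in S_R\), the restriction of \(\dot c(0)^\flat\) to \(T\Sigma\) is \(\pm dr\), and \(S_R\) has no focal point along \(c\) in \((0,\sigma_*)\).
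\end{defn}

\begin{lem}\label{lem:blueshift}
Let \(\gamma\colon[t_0,0)\to I^+(\Sigma)\) be a smooth future directed timelike curve such that \(r\) is unbounded on \(I^-(\gamma)\cap\Sigma\). For every \(\Lambda>0\) there is a radial ray \(c\) of radius \(R\geq\Lambda\) which ends at a point \(\gamma(t_*)\) and satisfies
\[
|g(\dot c(\sigma_*),\dot\gamma(t_*))|\geq\Lambda R .
\]
\end{lem}
\begin{proof}
The sets \(J^-(\gamma(t))\cap\Sigma\) are compact and increasing. Let \(F(t)\) be the maximum of \(\log r\) on this set. Then \(F\) is nondecreasing and tends to infinity as \(t\to0\). It is upper semicontinuous because the causal relation is closed. After increasing \(t_0\) we may assume that \(e^{F(t_0)}\) is a large radius, and at least \(\Lambda\).

Choose \(t_1\in(t_0,0)\) with \(F(t_1)-\Lambda t_1>F(t_0)-\Lambda t_0\). The function \(F(t)-\Lambda t\) attains its maximum over \([t_0,t_1]\) at some \(t_*>t_0\). Put \(R=e^{F(t_*)}\) and \(q=\gamma(t_*)\). Then \(q\in J^+(S_R)\). On the other hand \(q\notin I^+(S_R)\), since otherwise the open set \(I^-(q)\) would contain points of \(\Sigma\) with \(r>R\). By \cite[Theorem 10.51]{ONeill}, a causal curve from \(S_R\) to \(q\) is therefore a null geodesic which is normal to \(S_R\) and has no focal point before \(q\). With a suitable affine parameter it is a radial ray \(c\).

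Extend \(\dot c(\sigma_*)\) to a smooth null vector field along \(\gamma\) near \(t_*\), and follow the resulting geodesics back to \(\Sigma\). They meet \(\Sigma\) transversally, at points \(y(t)\) which depend smoothly on \(t\). The function \(f(t)=\log r(y(t))\) satisfies \(f\leq F\) with equality at \(t_*\). Hence \(f(t)-\Lambda t\leq f(t_*)-\Lambda t_*\) for \(t\) slightly smaller than \(t_*\), and so \(f'(t_*)\geq\Lambda\). If \(J\) is the variation field of a family of null geodesics, then \(g(\dot c,J)\) is constant along \(c\). Consequently
\[
|g(\dot c(\sigma_*),\dot\gamma(t_*))|=|g(\dot c(0),\dot y(t_*))|=|dr(\dot y(t_*))|=Rf'(t_*)\geq\Lambda R .\qedhere
\]
\end{proof}

The absence of focal points gives a smooth phase function along the ray. For \(y\in\Sigma\) near \(c(0)\), let \(L(y)\) be the future null vector with \(L(y)^\flat|_{T\Sigma}=\pm dr\), where the sign is that of \(c\). Put \(\Psi(y,\sigma)=\exp_y(\sigma L(y))\).

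\begin{lem}\label{lem:phase}
Let \(0<\sigma_3<\sigma_*\). There are a neighborhood \(V\subseteq\Sigma\) of \(c(0)\) and an open interval \(I\supset[0,\sigma_3]\) such that \(\Psi\) is a diffeomorphism from \(V\times I\) onto an open set. On this set the function \(\phi(\Psi(y,\sigma))=\pm r(y)\) has as its gradient the null geodesic vector field \(L=\Psi_*\partial_\sigma\).
\end{lem}
\begin{proof}
For \(Y\in T_y\Sigma\) the Jacobi field \(J=\Psi_*Y\) satisfies \(g(L,J)=\pm dr(Y)\) for all \(\sigma\). Let \(y=c(0)\), and suppose that \(J(\sigma')+b\dot c(\sigma')=0\) for some \(\sigma'\in(0,\sigma_3]\) and \(b\in\R\). Then \(dr(Y)=0\), so \(J(\sigma)+(b\sigma/\sigma')\dot c(\sigma)\) arises from a variation through geodesics normal to \(S_R\). It vanishes at \(\sigma'\), which is not a focal point, so it vanishes identically. This gives \(Y=0\) and \(b=0\). Thus \(\Psi\) is nonsingular along \(\{c(0)\}\times[0,\sigma_3]\), the case \(\sigma=0\) being clear. Since \(c\) is injective, the first claim follows. The second follows from \(g(L,J)=\pm dr(Y)\) and \(g(L,L)=0\).
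\end{proof}

\section{High-frequency waves along a ray}
We next construct approximate solutions of the vacuum equations. For \(z\in I^+(\Sigma)\) let \(K_z\) be the compact set \(J^-(z)\cap J^+(\Sigma)\).

\begin{defn}
A family of smooth Lorentzian metrics \(\hat g_\lambda\) on \(M\) is an \emph{approximate solution near \(K_z\)} if \(\hat g_\lambda=g\) outside a fixed compact set, and there is a relatively compact open set \(Z\supset K_z\) such that
\begin{equation}\label{eq:approx}
\|\hat g_\lambda-g\|_{C^j(M)}+\|\Ric(\hat g_\lambda)\|_{C^j(Z)}\lesssim\lambda^{j-s}\qquad\text{for all }j\geq0 .
\end{equation}
The data induced by \(\hat g_\lambda\) on \(\Sigma\) are denoted by \(\hat d_\lambda=(\hat h_\lambda,\hat k_\lambda)\).
\end{defn}

\begin{prop}\label{prop:wave}
For each \(d\in\cD\) there are constants \(R_0\) and \(C_0\) with the following property. Let \(c\) be a radial ray of radius \(R\geq R_0\), let \(0<\sigma_1<\sigma_2<\sigma_3<\sigma_*\), and let \(z\in I^+(\Sigma)\) satisfy \(c(\sigma_3)\notin J^-(z)\). Let \(T\) be a smooth future unit timelike vector field near \(c([\sigma_1,\sigma_2])\). Then for every sufficiently small neighborhood \(V\) of \(c(0)\) and every \(a_0\in C_c^\infty(V)\) there is an approximate solution near \(K_z\) such that:
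\begin{enumerate}
\item[(i)] \(\hat d_\lambda=d\) outside \(\supp a_0\), and for all \(j\geq0\)
\begin{equation}\label{eq:approxdata}
\|\hat h_\lambda-h\|_{C^j}+\lambda^{-1}\|\hat k_\lambda-k\|_{C^j}+\|\Phi(\hat d_\lambda)\|_{C^j}\lesssim\lambda^{j-s};
\end{equation}
\item[(ii)] \(\limsup_{\lambda\to\infty}\|\hat d_\lambda-d\|_{\cX}\leq C_0R^{s+\tau-n/2}\|a_0\|_{L^2(h)}\);
\item[(iii)] on the tube \(\cT=\Psi(V\times[\sigma_1,\sigma_2])\),
\[
\liminf_{\lambda\to\infty}\int_{\cT}|\nabla^{s-2}\Rm(\hat g_\lambda)|_T^2\dvol_g
\geq\frac{\|a_0\|_{L^2(h)}^2}{16}\,\inf_{V}\int_{\sigma_1}^{\sigma_2}g(L,T)^{2s}\,d\sigma .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Choose \(R_0\) so that \(e/2\leq h\leq2e\) on \(\{r\geq R_0/2\}\). Take \(V\) so small that Lemma~\ref{lem:phase} applies, that \(R/2\leq r\leq2R\) on \(V\), that \(T\) is defined near the closure of \(\cT\), and that \(\Psi(V\times\{\sigma_3\})\) is disjoint from the closed set \(J^-(z)\).

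On \(V\) choose orthonormal vector fields \(E_1,E_2\) tangent to the level sets of \(r\), and extend them by parallel transport along \(L\). The tensor
\[
P=E_1^\flat\otimes E_1^\flat-E_2^\flat\otimes E_2^\flat
\]
satisfies \(\tr P=0\), \(P(L,\cdot)=0\) and \(\nabla_LP=0\). Let \(a\) solve
\begin{equation}\label{eq:transport}
2L(a)+(\Div L)a=0,\qquad a|_V=a_0,
\end{equation}
and put \(A=aP\). For a symmetric tensor write \(\bar B=B-\frac12(\tr B)g\); this operation is invertible. With \(\alpha=-\Div A\), define \(B\) by
\[
\bar B=\alpha\otimes d\sigma+d\sigma\otimes\alpha-\alpha(L)\,d\sigma\otimes d\sigma ,
\]
so that \(\bar B(L,\cdot)=-\Div A\). Let
\[
H=\lambda^{-s}A\cos\lambda\phi+\lambda^{-s-1}B\sin\lambda\phi .
\]
In the following estimates each further derivative costs one power of \(\lambda\). The linearized Ricci tensor is
\[
2\Ric'_g(H)_{ab}=-\Box H_{ab}+\nabla_a(\Div\bar H)_b+\nabla_b(\Div\bar H)_a+(\Rm*H)_{ab}.
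\]
We have \(\Box H=O(\lambda^{-s})\), because \(L=\nabla\phi\) is null and \(2\nabla_LA+(\Box\phi)A=0\). Since \(\bar A=A\) and \(A(L,\cdot)=0\), the choice of \(B\) gives \(\Div\bar H=\lambda^{-s-1}(\Div\bar B)\sin\lambda\phi\). The terms of \(\Ric(g+H)\) which are nonlinear in \(H\) are \(O(\lambda^{2-2s})\). As \(s\geq2\), it follows that \(\Ric(g+H)=O(\lambda^{-s})\).

Let \(\psi\in C_c^\infty(I)\) be equal to \(1\) near \([0,\sigma_3]\), and put \(\hat g_\lambda=g+\psi(\sigma)H\). Points \(\Psi(y,\sigma)\) with \(\sigma<0\) or \(\sigma\geq\sigma_3\) lie neither in \(K_z\) nor in \(\Sigma\). Hence the error made by the cutoff is supported in a compact set disjoint from \(K_z\cup\Sigma\). This proves \eqref{eq:approx}. It also proves (i), since \(\Phi(\hat d_\lambda)\) consists of components of the Einstein tensor of \(\hat g_\lambda\).

On \(\Sigma\) we have \(\phi=\pm r\), \(P(\nu,\cdot)=0\) and \(|\nu(\phi)|=|dr|_h\in[1/2,2]\). Moreover
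\begin{align*}
\hat h_\lambda-h&=\lambda^{-s}a_0P\cos\lambda\phi+O(\lambda^{-s-1}),\\
\hat k_\lambda-k&=-\tfrac12\lambda^{1-s}\nu(\phi)a_0P\sin\lambda\phi+O(\lambda^{-s}).
\end{align*}
The only terms of the \(\cX\)-norm which survive as \(\lambda\to\infty\) are those of top order in which all derivatives fall on the phase. They carry the weight \(r^{s+\tau-n/2}\). This gives (ii), with \(C_0\) depending only on \(n\), \(s\) and \(\tau\).

In the same way we have on \(\cT\)
\[
\nabla^{s-2}\Rm(\hat g_\lambda)=\nabla^{s-2}\Rm(g)+\tfrac12a\cos^{(s-2)}(\lambda\phi)\,W+O(\lambda^{-1}),
\]
where \(\cos^{(s-2)}\) is the derivative of order \(s-2\) and
\[
W=(L^\flat)^{\otimes(s-2)}\otimes\bigl((L^\flat\otimes L^\flat)\cwedge P\bigr).
\]
Put \(\omega=-g(L,T)\) and \(E=E_1+\omega^{-1}g(E_1,T)L\). Then \(E\) is a unit vector orthogonal to \(T\) and \(L\), and \(P(E,E)=1\). Hence
\[
|W|_T\geq|W(T,\dots,T,T,E,T,E)|=\omega^s .
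\]
By the Riemann--Lebesgue lemma, the left hand side of (iii) is at least \(\frac18\int_{\cT}a^2\omega^{2s}\dvol_g\). Equation \eqref{eq:transport} says that \(\Div(a^2L)=0\). Thus in the coordinates \((y,\sigma)\) the measure \(a^2\dvol_g\) is \(a_0^2|g(L,\nu)|\dvol_h\,d\sigma\). Since \(|g(L,\nu)|\geq1/2\), we obtain (iii).
\end{proof}

\section{Correction to exact solutions}
We first correct the data and then show that their development follows the approximate solution. The data \(\hat d_\lambda\) do not converge to \(d\) in \(\cX\). It is therefore important that \(\delta_0\) in Proposition~\ref{prop:constraints} depends only on \(d\). Let \(\cY\) be the space of pairs consisting of a function and a one-form of class \(H^{s-2}_{\tau+2}\). For a function \(f\) and a vector field \(X\) of class \(H^s_\tau\), put
\[
Q(f,X)=\Bigl(fh,\ \mathcal L_Xh-\frac{\Div_hX}{n-1}\,h\Bigr)\in\cX .
\]

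\begin{lem}\label{lem:rightinverse}
The derivative \(\Phi'_d\colon\cX\to\cY\) has a right inverse of the form \(Sy=Qw(y)+m(y)\). Here \(w\) is a bounded linear map into \(H^s_\tau\), and \(m\) is a bounded linear map into a finite-dimensional space of smooth compactly supported pairs.
\end{lem}
\begin{proof}
The principal part of \(\Phi'_dQ(f,X)\) is \((-(n-1)\Delta_hf,\Delta_hX^\flat)\). On sections supported in \(\{r\geq\rho\}\), the operator \(\Phi'_dQ\) differs from its Euclidean counterpart by an operator whose norm tends to zero as \(\rho\to\infty\). The Euclidean Laplacian is invertible for our weights. Patching inverses in the ends with an interior parametrix, we see that \(\Phi'_dQ\) is Fredholm. In particular \(\Phi'_d\) has closed range.

To see that \(\Phi'_d\) is onto we use the following result of Mao and Tao \cite[Sections 2 and 3]{MaoTao}. For \(0<\tau<n-2\), the linearization of \(\Phi\) at the trivial data on \(\R^n\) has a bounded right inverse \(S_0\colon\cY\to\cX\), given by convolution with kernels supported in any prescribed solid convex cone. We choose the cone so that \(S_0\) preserves supports in the half-spaces \(\Pi=\{x^1\geq\rho\}\). For large \(\rho\) we regard \(\Pi\) as a subset of one end. Then \(\Phi'_dS_0\) is a small perturbation of the identity on the elements of \(\cY\) supported in \(\Pi\), so all of these lie in the range of \(\Phi'_d\).

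Suppose that \(\xi\in\cY^*\) annihilates the range. Then \(\xi\) is a distribution which vanishes in the interior of \(\Pi\) and satisfies \((\Phi'_d)^*\xi=0\). It is smooth since \((\Phi'_dQ)^*\) is elliptic. The equation \((\Phi'_d)^*\xi=0\) is the equation for Killing initial data, and it determines \(D^2\xi\) linearly in terms of \(\xi\) and \(D\xi\). Since \(\Sigma\) is connected, \(\xi=0\).

Thus \(\Phi'_d\) is onto. By density, the range of \(\Phi'_dQ\) has a complement spanned by the images of finitely many smooth compactly supported pairs. The lemma follows.
\end{proof}

\begin{prop}\label{prop:constraints}
For each \(d\in\cD\) there is \(\delta_0>0\) with the following property. Let \(\hat d_\lambda\) be smooth pairs which agree with \(d\) outside a compact set \(\Sigma_0\) and satisfy \eqref{eq:approxdata} and \(\|\hat d_\lambda-d\|_{\cX}\leq\delta_0\). Then there are \(d_\lambda\in\cD\) such that \(d_\lambda\to d\) smoothly on compact subsets of \(\Sigma\setminus\Sigma_0\), and
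\begin{equation}\label{eq:close}
\|d_\lambda-\hat d_\lambda\|_{\cX}\lesssim\lambda^{-2},\qquad
d_\lambda-\hat d_\lambda\text{ is bounded in }H^{s+1}_{\mathrm{loc}}\times H^s_{\mathrm{loc}} .
\end{equation}
\end{prop}
\begin{proof}
Choose \(\delta_0\) so that \(\Phi\) is defined and \(\|\Phi'_{d_1}-\Phi'_d\|\,\|S\|\leq1/2\) when \(\|d_1-d\|_{\cX}\leq2\delta_0\). On the ball of radius \(\delta_0/\|S\|\) in \(\cY\), the map \(y\mapsto y-\Phi(\hat d_\lambda+Sy)\) has Lipschitz constant at most \(1/2\). By \eqref{eq:approxdata} we have \(\|\Phi(\hat d_\lambda)\|_{\cY}\lesssim\lambda^{-2}\), so there is a fixed point of norm \(O(\lambda^{-2})\). We obtain a solution of the constraints
\[
d_\lambda=\hat d_\lambda+m+Qw,\qquad\|w\|_{H^s_\tau}+\|m\|\lesssim\lambda^{-2}.
\]

It remains to prove local estimates for \(w\). It solves a system
\begin{equation}\label{eq:elliptic}
\mathcal A\cdot D^2w+q(b_\lambda,w,Dw)=-\Phi(\hat d_\lambda+m).
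\end{equation}
The coefficient \(\mathcal A\) is a smooth function of the point and of the metric of \(d_\lambda\). This metric converges to \(h\) in a H\"older norm, so the system is elliptic with uniformly H\"older continuous principal coefficients. The term \(q\) is smooth, is a polynomial of degree at most two in \(Dw\), and vanishes when \((w,Dw)=0\). Its argument \(b_\lambda\) consists of the \(2\)-jet of the first component of \(\hat d_\lambda+m\) and the \(1\)-jet of the second. Locally \(b_\lambda\) is bounded in \(C^0\) and is \(O(\lambda)\) in \(C^{s-1}\), and the right hand side of \eqref{eq:elliptic} is \(O(\lambda^{-1})\) in \(C^{s-1}\).

Since \(s>n/2\), we know that \(w\) is bounded in \(W^{2,p}_{\mathrm{loc}}\) for some \(p>n/2\). If \(p<n\), the Sobolev inequality and the interior \(L^p\)-estimate replace \(1/p\) by \(2/p-2/n<1/p\). After finitely many such steps \(w\) is bounded in \(W^{2,p}_{\mathrm{loc}}\) for all \(p<\infty\). Hence it is locally bounded in \(C^1\), and it is smooth by Schauder theory.

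The Moser inequalities now give, on compact sets,
\[
\|q(b_\lambda,w,Dw)\|_{H^{s-1}}\lesssim\lambda\|w\|_{H^s}\lesssim\lambda^{-1}
\]
and
\[
\|[D^{s-1},\mathcal A]D^2w\|_{L^2}\lesssim\|D\mathcal A\|_{L^\infty}\|Dw\|_{H^{s-1}}+\|D\mathcal A\|_{H^{s-1}}\|Dw\|_{L^\infty}\lesssim1 .
\]
By the interior \(L^2\)-estimate, \(w\) is bounded in \(H^{s+1}_{\mathrm{loc}}\). This proves \eqref{eq:close}. Outside \(\Sigma_0\) all derivatives of \(b_\lambda\) are locally bounded, and so the same holds for \(w\). As \(w\to0\) in \(H^s_\tau\), it converges smoothly there.
\end{proof}

\begin{prop}\label{prop:evolution}
Let \(\hat g_\lambda\) be an approximate solution near \(K_z\), and let \(d'_\lambda\in\cD\) satisfy \eqref{eq:close} in place of \(d_\lambda\). Then there are smooth Lorentzian metrics \(g'_\lambda\) near \(K_z\) such that:
\begin{enumerate}
\item[(i)] a neighborhood of \(K_z\) with the metric \(g'_\lambda\) embeds isometrically in \(M(d'_\lambda)\), by a map which preserves time orientation and is the identity on \(\Sigma\);
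\item[(ii)] \(g'_\lambda\to g\) in \(C^1(K_z)\);
\item[(iii)] \(\nabla^{s-2}\Rm(g'_\lambda)-\nabla^{s-2}\Rm(\hat g_\lambda)\to0\) in \(L^2(K_z)\).
\end{enumerate}
\end{prop}
\begin{proof}
We drop the index \(\lambda\). Write \(M=\R\times\Sigma\) and \(g=-\beta\,dt^2+h_t\), with \(\Sigma=\{t=0\}\). Choose \(t_1>0\) and a compact smooth domain \(\Sigma_1\) such that the interior of \([-t_1,t_1]\times\Sigma_1\) contains \(\overline Z\) and the support of \(\hat g-g\). Embed \(\Sigma_1\) in a closed manifold \(\Sigma_2\) and extend \(\beta\), \(h_t\) and \(e\) arbitrarily. We work on \([-t_1,t_1]\times\Sigma_2\). Let \(\zeta\in C_c^\infty(Z)\) be equal to \(1\) on an open set \(Z'\supset K_z\).

\emph{The reduced equation.}
For \(g'=\hat g+u\) put \(Y^c=g'^{ab}(\Gamma'^c_{ab}-\hat\Gamma^c_{ab})\). We solve
\begin{equation}\label{eq:reduced}
\Ric(g')-\tfrac12\mathcal L_Yg'=(1-\zeta)\Ric(\hat g).
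\end{equation}
At \(t=0\) we require that \(g'\) has the lapse and shift of \(\hat g\), induces the data \(\hat d+\zeta(d'-\hat d)\), and satisfies \(Y=0\). These conditions express \((u,\partial_tu)|_{t=0}\) as a smooth function of the \(1\)-jet of \(\hat g\) and of
\[
v_0=\bigl(\zeta(h'-\hat h),\,D(\zeta(h'-\hat h)),\,\zeta(k'-\hat k)\bigr),
\]
and this function vanishes when \(v_0=0\). The left hand side of \eqref{eq:reduced} is the sum of \(-\frac12g'^{ab}\hat\nabla_a\hat\nabla_bu+\Ric(\hat g)\) and lower order terms which vanish with \((u,\hat\nabla u)\). After division by \(g'^{00}\) the equation becomes
\begin{equation}\label{eq:wave}
\partial_t^2u-G(\hat g+u)\cdot D\partial u=F(b,u,\partial u)+f .
\end{equation}
Here \(\partial u=(\partial_tu,Du)\), \(b\) is the \(2\)-jet of \(\hat g\), and \(f=2\zeta\Ric(\hat g)/\hat g^{00}\). The function \(F\) is smooth, is a polynomial of degree at most two in \(\partial u\), and satisfies \(F(b,0,0)=0\).

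\emph{The energy estimate.}
Put \(\mu=\lambda^{2/s}\leq\lambda\), and on each slice use the norm
\[
\|v\|_\mu=\sum_{j=0}^s\mu^{-j}\|D^jv\|_{L^2}.
\]
For \(0\leq j\leq s\) we have \(j+2-s\leq2j/s\), so \eqref{eq:approx} gives
\begin{equation}\label{eq:coefficients}
|D^jb|\lesssim\mu^j\quad(0\leq j\leq s),\qquad\|f\|_\mu\lesssim\mu^{-s}.
\end{equation}
By \eqref{eq:close}, \(v_0\) is \(O(\lambda^{-2})=O(\mu^{-s})\) in \(H^{s-1}\) and \(O(1)\) in \(H^s\). Thus \(\|v_0\|_\mu\lesssim\mu^{-s}\).

The Sobolev and Moser inequalities \cite[Chapter 13]{Taylor} hold with uniform constants for the metrics \(\mu^2e\). In our notation they state that
\begin{gather*}
\|v\|_{L^\infty}\lesssim\mu^{n/2}\|v\|_\mu,\qquad\|F_1(b,v)\|_\mu\lesssim\|v\|_\mu,\\
\mu^{-i-j}\|D^iv\otimes D^jw\|_{L^2}\lesssim\|v\|_{L^\infty}\|w\|_\mu+\|v\|_\mu\|w\|_{L^\infty}\quad(i+j\leq s).
\end{gather*}
In the second inequality \(F_1\) is any smooth function with \(F_1(b,0)=0\), the section \(v\) is uniformly small, and we have used \eqref{eq:coefficients}.

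Let \(\mathcal E(t)=\|u(t)\|_\mu+\|\partial u(t)\|_\mu\). The inequalities above give \(\mathcal E(0)\lesssim\mu^{-s}\). Consider a time interval on which a smooth solution exists and \(|u|+|\partial u|\) is at most a small fixed constant. Apply \(\mu^{-j}D^j\) to \eqref{eq:wave} for \(j\leq s\). The right hand side is then \(O(\mathcal E+\mu^{-s})\) in \(L^2\). Up to terms of lower order, the commutator on the left consists of terms \(\mu^{-j}D^i(DG)\,D^{j-i}\partial u\) with \(0\leq i<j\). Now \(DG\) is the sum of a function of \(b\) and a function of \((b,u,Du)\) which vanishes with \((u,Du)\). Hence the commutator is \(O(\mathcal E)\) in \(L^2\). The metric \(g'\) is bounded in \(C^1\), so the basic energy inequality and Gr\"onwall's lemma yield
\[
\mathcal E(t)\lesssim\mu^{-s},\qquad|u|+|\partial u|\lesssim\mu^{n/2-s}.
\]
The last quantity tends to zero. By local existence and the \(C^1\) continuation criterion for quasilinear wave equations \cite[Chapter 16]{Taylor}, the solution exists and satisfies these bounds for \(|t|\leq t_1\). This proves (ii).

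\emph{Curvature.}
The bound for \(\mathcal E\) shows that \(\partial_t^iu\to0\) in \(H^{s-i}\), uniformly in \(t\), for \(i=0,1\). In spacetime, \(b\) is bounded in \(C^{s-2}\) and \(f\to0\) in \(C^{s-2}\). Multiplication is continuous from \(H^{s-i}\times H^{s-j}\) to \(H^{s-i-j}\) when \(i+j\leq s\). Differentiating \eqref{eq:wave} in time, we therefore obtain the same convergence for all \(i\leq s\) by induction. The difference in (iii) is a sum of bounded coefficients times nonempty products of \(u\) and its derivatives, of total order at most \(s\). Hence it tends to zero in \(L^2\).

\emph{The embedding.}
On \(Z'\) the right hand side of \eqref{eq:reduced} vanishes, and on \(Z'\cap\Sigma\) the data are the vacuum data \(d'\). Thus \(Y=0\) and \(\Ric(g')=0\) in the domain of dependence of \(Z'\cap\Sigma\) in \((Z',g')\), and this domain embeds in \(M(d')\). We claim that it contains \(K_z\) for large \(\lambda\). If not, then for a sequence \(\lambda\to\infty\) there are past directed \(g'\)-causal curves in \(\overline{Z'}\cap\{t\geq0\}\) from \(K_z\) to \(\partial Z'\). Parametrized by \(t\) they are uniformly Lipschitz, and a subsequence converges to a \(g\)-causal curve. Its endpoint lies in \(J^-(K_z)\cap J^+(\Sigma)=K_z\) and in \(\partial Z'\), which is impossible. This proves (i).
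\end{proof}

\section{Probes encoding extendibility}\label{sec:probes}
Extensions of different developments have no obvious relation to each other. We will record the existence of an extension by a structure inside the development, and attach this structure to a geodesic starting on \(\Sigma\).

\begin{defn}
An \emph{\(N\)-probe} in \((M,g)\) consists of an open set \(\Omega\subseteq M\), a smooth future unit timelike vector field \(T\) on \(\Omega\), and a function \(\chi\in C^\infty(M)\) which vanishes outside \(\Omega\), such that:
\begin{enumerate}
\item[(P1)] \(\int|\nabla_{\dot\ell}T|\leq N\) along every smooth causal curve \(\ell\) in \(\Omega\);
\item[(P2)] \(|d\chi|_T\leq N\) on \(\Omega\);
\item[(P3)] \(\int_\Omega|\nabla^{s-2}\Rm(g)|_T^2\dvol_g\leq N\).
\end{enumerate}
\end{defn}

Let \(\gamma\) be a future exit curve in an \(H^s\)-extension of \(M\). After reparametrizing \(\gamma\), we can choose coordinates \((x^0,x')\) around \(\gamma(0)\) in which \(\gamma(t)=(t,0)\) and \(\tilde g\) is the Minkowski metric at the origin. Let \(U\) be a relatively compact coordinate cube around the origin, and let \(T=\pm\partial_0/|\partial_0|_{\tilde g}\). We take \(U\) so small that on \(U\):
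\begin{itemize}
\item nonzero vectors with \(|X'|\leq|X^0|/2\) are timelike;
\item causal vectors satisfy \(|X'|\leq2|X^0|\);
\item \(|X|/2\leq|X|_T\leq2|X|\), where \(|X|\) is the Euclidean norm.
\end{itemize}
Put \(\Omega=U\cap M\), and on each component of \(\Omega\) choose the sign which makes \(T\) future directed. Let \(\chi\in C_c^\infty(U)\) be equal to \(1\) near the origin.

\begin{lem}\label{lem:probe}
The triple \((\Omega,T,\chi|_M)\) is an \(N\)-probe for some positive integer \(N\).
\end{lem}
\begin{proof}
Property (P2) is clear. A causal curve in \(\Omega\) can be parametrized by \(x^0\), and it then has bounded Euclidean speed. Hence the integral in (P1) is at most a constant times \(\int\|\partial\tilde g(x^0,\cdot)\|_{L^\infty}\,dx^0\). This is finite if \(\tilde g\) is Lipschitz. It is also finite if \(s-1>n/2\), by the Sobolev inequality on the slices of \(U\).

The components of \(\nabla^{s-2}\Rm\) are sums of bounded coefficients times products \(\partial^{\alpha_1}\tilde g\cdots\partial^{\alpha_l}\tilde g\) with \(\sum|\alpha_i|=s\). Since \(\tilde g\in H^s\cap L^\infty\), the Gagliardo--Nirenberg inequality gives \(\partial^\alpha\tilde g\in L^{2s/|\alpha|}(U)\). Now (P3) follows from H\"older's inequality.
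\end{proof}

Let \(B_\rho\) be the open coordinate ball of radius \(\rho\) around the origin. Choose \(\rho\) so small that \(B_{5\rho}\subseteq U\), that \(\chi=1\) on \(B_\rho\), and that \(\gamma(t)=(t,0)\in I^+(\Sigma)\) for \(-4\rho\leq t<0\). The last condition can be met because \(\gamma\) is future inextendible in \(M\). The next lemma is a homotopy argument of the kind used in \cite{SbierskiC0}.

\begin{lem}\label{lem:past}
Let \(\ell\colon[0,1]\to B_\rho\) be a piecewise smooth causal curve along which \(x^0\) decreases, with \(\ell(0)=\gamma(t)\) for some \(t<0\). Then \(\ell\) is a past directed curve in \(I^+(\Sigma)\subseteq M\).
\end{lem}
\begin{proof}
Let \(p=\gamma(-4\rho)\). Coordinate segments from \(p\) to points of \(B_\rho\) are timelike. Let \(\ell_u\) be the causal curve which runs straight from \(p\) to \(\ell(u)\) and then backwards along \(\ell\) to \(\ell(0)\). Consider the set of \(u\) such that \(\ell_{u'}\) lies in \(M\) for all \(u'\leq u\). It contains \(0\), since \(\ell_0\) is part of \(\gamma\). It is open in \([0,1]\) because \(M\) is open. It is closed because the curves in question are future directed, and so lie in the compact subset \(J^+(p)\cap J^-(\ell(0))\) of \(M\). Hence it contains \(1\).
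\end{proof}

Choose \(\eps>0\) with
\begin{equation}\label{eq:eps}
11\eps\leq\rho,\qquad 60\,\eps Ne^{2N+3}\leq1 .
\end{equation}
Fix once and for all a countable dense subset \(\mathcal V\) of \(\R\times T\Sigma\). For \(v=(\alpha,X)\in\mathcal V\) and \(d\in\cD\), let \(\eta_{v,d}\) be the geodesic in \(M(d)\) with initial velocity \(\alpha\nu+X\). The geodesic through \(\gamma(-10\eps)\) in the direction of \(T\) meets \(\Sigma\) in the past. By continuous dependence there is \(v\in\mathcal V\) such that \(\eta=\eta_{v,d}\) is future timelike and defined on \([0,1]\), and the point \(o=\eta(1)\) satisfies \(|o-\gamma(-10\eps)|<\eps\) and
\begin{equation}\label{eq:anchor}
\chi(o)=1,\qquad\theta\bigl(T,\dot\eta(1)/|\dot\eta(1)|_g\bigr)<1 .
\end{equation}

\begin{defn}
Let \(\cB_{v,N}\) be the set of \(d\in\cD\) such that \(M(d)\) has an \(H^s\)-extension and a future exit curve with unbounded trace for which the choices in this section can be made with the given \(v\) and \(N\).
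\end{defn}

We have shown that these countably many sets cover all data which admit a future exit curve with unbounded trace.

\section{Baire category}
It remains to show that the wave forces the data out of the closure of \(\cB_{v,N}\).

\mainthm*
\begin{proof}
The space \(\cD\) is a Baire space, and time reversal \((h,k)\mapsto(h,-k)\) is a homeomorphism. It is therefore enough to show that each \(\cB_{v,N}\) is nowhere dense. Suppose that \(\cB_{v,N}\) is dense in a nonempty open set \(\cO\). Pick \(d\in\cB_{v,N}\cap\cO\), and fix an extension, a curve \(\gamma\) and all the objects of Section~\ref{sec:probes} for \(d\).

There are \(\delta\in(0,\delta_0]\), \(R_1\) and \(j_1\) such that \(\cO\) contains every element of \(\cD\) which is within \(2\delta\) of \(d\) both in \(\cX\) and in \(C^{j_1}(\{r\leq R_1\})\). Let \(\Lambda>\max(1,R_0,2R_1)\). It will be chosen at the end, and none of the objects fixed so far depend on it.

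\emph{Step 1: the ray.}
Apply Lemma~\ref{lem:blueshift} to \(\gamma|_{[-\eps/4,0)}\) to obtain a radial ray \(c\) of radius \(R\geq\Lambda\). By Lemma~\ref{lem:past}, when \(c\) is followed to the past it leaves \(B_\eps\) before it reaches \(\Sigma\). Hence there are \(0<\sigma_1<\sigma_2<\sigma_*\) with \(c([\sigma_1,\sigma_*])\subset B_\eps\) and \(|c(\sigma_2)-c(\sigma_1)|\geq\eps/2\).

Put \(\omega=-g(\dot c,T)\). Since \(\dot\gamma\) is a multiple of \(T\) of length at most \(2\), we have \(\omega(\sigma_*)\geq\Lambda R/2\). The component of \(\dot c\) orthogonal to \(T\) has length \(\omega\), so \(|\dot\omega|\leq\omega|\nabla_{\dot c}T|\). By (P1), \(\omega\geq e^{-N}\Lambda R/2\) on \([\sigma_1,\sigma_*]\). Furthermore \(|\dot c|\leq2|\dot c|_T\leq3\omega\), so \(\int_{\sigma_1}^{\sigma_2}\omega\,d\sigma\geq\eps/6\). It follows that
\begin{equation}\label{eq:gain}
\int_{\sigma_1}^{\sigma_2}\omega^{2s}\,d\sigma\geq2\kappa(\Lambda R)^{2s-1},\qquad\text{where }\kappa=\frac\eps{12}\Bigl(\frac{e^{-N}}2\Bigr)^{2s-1}.
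\end{equation}

\emph{Step 2: the wave.}
Fix \(\sigma_3\in(\sigma_2,\sigma_*)\). We have \(c(\sigma_3)\notin J^-(c(\sigma_2))\) and the causal relation is closed. Hence there is \(z\in I^+(c(\sigma_2))\) with \(c(\sigma_3)\notin J^-(z)\).

A coordinate segment from a point within \(\eps\) of \(\gamma(-10\eps)\) to a point of \(B_\eps\) lies in \(B_\rho\) and has Euclidean length at most \(12\eps\). Its direction satisfies \(|X'|\leq X^0/4\). By Lemma~\ref{lem:past}, the segments from \(o\) to the points of \(c([\sigma_1,\sigma_2])\) are future directed timelike curves in \(I^+(\Sigma)\). Their union is thus a compact subset of the open set \(\Omega\cap I^+(\Sigma)\cap I^-(z)\). Let \(C\) be a compact neighborhood of it in that set.

Choose \(V\) so small that the following hold:
\begin{itemize}
\item Proposition~\ref{prop:wave} applies, and \(r>R_1\) on \(V\);
\item \(\cT\subset B_\eps\), and the segments from all points sufficiently near \(o\) to points of \(\cT\) lie in \(C\);
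\item the integral in \eqref{eq:gain} is at least \(\kappa(\Lambda R)^{2s-1}\) along every ray of \(\cT\).
\end{itemize}
Choose \(a_0\in C_c^\infty(V)\) with \(C_0R^{s+\tau-n/2}\|a_0\|_{L^2(h)}=\delta/2\). Let \(\hat g_\lambda\) be given by Proposition~\ref{prop:wave}, and \(d_\lambda\) by Proposition~\ref{prop:constraints}. Then \(d_\lambda\in\cO\) for large \(\lambda\).

By density there is \(d'_\lambda\in\cB_{v,N}\) within \(\lambda^{-2}\) of \(d_\lambda\) both in \(\cX\) and in \(C^{s+1}(\{r\leq\lambda\})\). These data also satisfy \eqref{eq:close}, so Proposition~\ref{prop:evolution} provides metrics \(g'_\lambda\). Parts (iii) of Propositions~\ref{prop:wave} and~\ref{prop:evolution} give
\begin{equation}\label{eq:lower}
\liminf_{\lambda\to\infty}\int_{\cT}|\nabla^{s-2}\Rm(g'_\lambda)|_T^2\dvol_g
\geq\frac{\kappa\delta^2}{64C_0^2}\,\Lambda^{2s-1}R^{n-1-2\tau}
\geq\frac{\kappa\delta^2}{64C_0^2}\,\Lambda^{2s-1}.
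\end{equation}

\emph{Step 3: comparison of the probes.}
Since \(d'_\lambda\in\cB_{v,N}\), the spacetime \(M(d'_\lambda)\) has an \(N\)-probe \((\Omega',T',\chi')\) which satisfies \eqref{eq:anchor} at the point \(o'=\eta_{v,d'_\lambda}(1)\). We regard \((K_z,g'_\lambda)\) as a subset of \(M(d'_\lambda)\), and we let \(T_\lambda\) be the normalization of \(T\) with respect to \(g'_\lambda\).

The geodesic \(\eta_{v,d}|_{[0,1]}\) lies in \(I^-(z)\cap J^+(\Sigma)\), and \(g'_\lambda\) converges in \(C^1(K_z)\) to the smooth metric \(g\). Hence \(\eta_{v,d'_\lambda}\to\eta_{v,d}\) in \(C^1([0,1])\). In particular \(o'\to o\). By \eqref{eq:anchor} for both probes and the triangle inequality, \(\theta(T_\lambda,T')\leq2\) at \(o'\) for large \(\lambda\). Here and in the next two paragraphs, metric notions refer to \(g'_\lambda\).

Let \(\ell\) be the coordinate segment from \(o'\) to a point of \(\cT\). For large \(\lambda\), uniformly in that point, \(\ell\) lies in \(C\), is timelike, and satisfies
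\[
\int|\dot\ell|_{T_\lambda}\leq30\eps,\qquad\int|\nabla_{\dot\ell}T_\lambda|\leq N+1 .
\]
The second bound follows from (P1) for \(T\) and the \(C^1\)-convergence on \(C\).

Consider the largest initial part of \(\ell\) on which \(\chi'>0\). It lies in \(\Omega'\). By parallel transport to \(o'\), the fields \(T_\lambda\) and \(T'\) along it become curves in one hyperbolic space, of lengths at most \(N+1\) and \(N\). Hence \(\theta(T_\lambda,T')\leq2N+3\) on this part. By \eqref{eq:boost}, (P2) and \eqref{eq:eps} we have there
\[
\chi'\geq1-30\,\eps Ne^{2N+3}\geq\tfrac12 ,
\]
so the part is all of \(\ell\). We conclude that \(\cT\subseteq\Omega'\), and that \(\theta(T_\lambda,T')\leq2N+3\) on \(\cT\).

The tensor \(\nabla^{s-2}\Rm\) has rank \(s+2\), and \(g'_\lambda\to g\) uniformly on \(\cT\). Thus \eqref{eq:boost} and (P3) for \(T'\) give
\[
\limsup_{\lambda\to\infty}\int_{\cT}|\nabla^{s-2}\Rm(g'_\lambda)|_T^2\dvol_g\leq Ne^{2(s+2)(2N+3)} .
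\]
The constants \(N\), \(\kappa\), \(\delta\) and \(C_0\) are independent of \(\Lambda\). For large \(\Lambda\) this contradicts \eqref{eq:lower}.
\end{proof}

The hypothesis \(\tau\leq(n-1)/2\) was used only in the last inequality of \eqref{eq:lower}. The waves are unbounded in \(H^{s+1}\) as \(\lambda\to\infty\). To treat a topology which controls all derivatives at infinity by this method, one would need to know how large \(\lambda\) must be in terms of \(R\), and that depends on the geometry of the development.

\appendix
\section{Weighted spaces and maximal developments}\label{app}
\subsection{Weighted spaces}
We use the following facts, for which we refer to \cite{BartnikMass}, \cite{CBBook} and \cite[Section 3]{MaoTao}. Smooth compactly supported sections are dense in \(H^j_\tau\). Since \(s>n/2\), we have \(\sup r^\tau|u|\leq C\|u\|_{H^s_\tau}\), and multiplication is continuous from \(H^{s-i}_{\tau_1}\times H^{s-j}_{\tau_2}\) to \(H^{s-i-j}_{\tau_1+\tau_2}\) when \(i,j\geq0\) and \(i+j\leq s\). Consequently the pairs with \(h\) positive definite form an open subset of \((e,0)+\cX\), on which \(\Phi\) is a smooth map to \(\cY\). For \(0<\tau<n-2\) the Laplacian of \(\R^n\) is an isomorphism from \(H^s_\tau\) to \(H^{s-2}_{\tau+2}\).

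The smooth elements of \(\cX\), with the norm of \(\cX\) and the local \(C^j\)-norms, form a Fr\'echet space. Up to translation, \(\cD\) is a closed subset of an open subset of this space. It is therefore completely metrizable, and hence a Baire space.

\subsection{Maximal developments}
Smooth vacuum data \(d\) on \(\Sigma\) have a maximal globally hyperbolic vacuum development \(M(d)\), unique up to isometry. Every globally hyperbolic vacuum development of the restriction of \(d\) to an open subset of \(\Sigma\) embeds isometrically in \(M(d)\), compatibly with the data and the time orientation. See \cite{CBGeroch} and \cite[Chapter 7]{HawkingEllis}. By \cite{BernalSanchez}, \(M(d)\) can be written as \(\R\times\Sigma\) with metric \(-\beta\,dt^2+h_t\), in such a way that the initial hypersurface is \(\{t=0\}\).

Finally, let \(Y\) be defined by a smooth background metric as in the proof of Proposition~\ref{prop:evolution}. Suppose that \(\Ric(g')=\frac12\mathcal L_Yg'\) on a globally hyperbolic spacetime, and that \(Y=0\) and the vacuum constraints hold on a spacelike Cauchy hypersurface. Then \(Y\) solves a homogeneous linear wave equation with vanishing Cauchy data, so \(Y=0\) and \(g'\) is Ricci flat \cite[Chapter VI]{CBBook}.

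\begin{thebibliography}{99}

\bibitem{BartnikMass}
R.~Bartnik.
The mass of an asymptotically flat manifold.
{\em Comm. Pure Appl. Math.}, 39:661--693, 1986.

\bibitem{BartnikPhase}
R.~Bartnik.
Phase space for the Einstein equations.
{\em Comm. Anal. Geom.}, 13:845--885, 2005.

\bibitem{BernalSanchez}
A.~N. Bernal and M.~S\'anchez.
Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions.
{\em Lett. Math. Phys.}, 77:183--197, 2006.

\bibitem{CBWaves}
Y.~Choquet-Bruhat.
Construction de solutions radiatives approch\'ees des \'equations d'Einstein.
{\em Comm. Math. Phys.}, 12:16--35, 1969.

\bibitem{CBBook}
Y.~Choquet-Bruhat.
{\em General relativity and the Einstein equations}.
Oxford University Press, 2009.

\bibitem{CBGeroch}
Y.~Choquet-Bruhat and R.~Geroch.
Global aspects of the Cauchy problem in general relativity.
{\em Comm. Math. Phys.}, 14:329--335, 1969.

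\bibitem{Christodoulou}
D.~Christodoulou.
On the global initial value problem and the issue of singularities.
{\em Classical Quantum Gravity}, 16:A23--A35, 1999.

\bibitem{CorvinoSchoen}
J.~Corvino and R.~M. Schoen.
On the asymptotics for the vacuum Einstein constraint equations.
{\em J. Differential Geom.}, 73:185--217, 2006.

\bibitem{DafermosLuk}
M.~Dafermos and J.~Luk.
The interior of dynamical vacuum black holes I: The \(C^0\)-stability of the Kerr Cauchy horizon.
arXiv:1710.01722.

\bibitem{DSR}
M.~Dafermos and Y.~Shlapentokh-Rothman.
Rough initial data and the strength of the blue-shift instability on cosmological black holes with \(\Lambda>0\).
arXiv:1805.08764.

\bibitem{EarmanNorton}
J.~Earman and J.~D. Norton.
Forever is a day: supertasks in Pitowsky and Malament--Hogarth spacetimes.
{\em Philos. Sci.}, 60:22--42, 1993.

\bibitem{Gurriaran}
S.~Gurriaran.
Non-linear instability of the Kerr Cauchy horizon near \(i_+\).
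arXiv:2603.17911.

\bibitem{HawkingEllis}
S.~W. Hawking and G.~F.~R. Ellis.
{\em The large scale structure of space-time}.
Cambridge University Press, 1973.

\bibitem{Larsson}
E.~Larsson.
Generic metrics satisfy the generic condition.
arXiv preprint, 2017.

\bibitem{LukOh}
J.~Luk and S.-J. Oh.
Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data I, II.
{\em Ann. of Math.}, 190:1--111, 2019, and {\em Ann. PDE}, 5, 2019.

\bibitem{LukSbierski}
J.~Luk and J.~Sbierski.
The formation of a weak null singularity in the interior of generic rotating black holes.
arXiv:2604.04877.

\bibitem{MaoTao}
Y.~Mao and Z.~Tao.
Localized initial data for Einstein equations.
arXiv:2210.09437.

\bibitem{ONeill}
B.~O'Neill.
{\em Semi-Riemannian geometry}.
Academic Press, 1983.

\bibitem{OpenAI}
OpenAI.
Generic future inextendibility with square-integrable connection near a fixed Kerr spacetime.
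Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{Penrose}
R.~Penrose.
Structure of space-time.
In {\em Battelle Rencontres}, pages 121--235. Benjamin, 1968.

\bibitem{SbierskiBeams}
J.~Sbierski.
Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes.
{\em Anal. PDE}, 8:1379--1420, 2015.

\bibitem{SbierskiC0}
J.~Sbierski.
The \(C^0\)-inextendibility of the Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry.
{\em J. Differential Geom.}, 108:319--378, 2018.

\bibitem{SbierskiHolonomy}
J.~Sbierski.
On holonomy singularities in general relativity and the \(C^{0,1}_{\mathrm{loc}}\)-inextendibility of space-times.
{\em Duke Math. J.}, 171:2881--2942, 2022.

\bibitem{Taylor}
M.~E. Taylor.
{\em Partial differential equations III: Nonlinear equations}.
Springer, second edition, 2011.

\end{thebibliography}

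\end{document}
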